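\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Linear-Time Codes on Turing Machines\\ from Order-Preserving Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct asymptotically good binary codes that a deterministic multitape Turing machine encodes and decodes in $O(n)$ steps, with no advice or preprocessing. Over large constant alphabets we get the same running time with parameters arbitrarily close to the Singleton bound. This holds for errors and erasures, and also for insertions and deletions.

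The linear-time codes of Spielman~\cite{Spi96} and Guruswami--Indyk~\cite{GI05} rely on random access to memory. For insertions and deletions near the Singleton bound, the best earlier decoding time we know of is $n\polylog n$, even with random access~\cite{HRS19}.

We build on the observation of Kopparty, Ron-Zewi and Saraf~\cite{KRS23} that the routed product needs only mild expansion from its outer graph. This lets us choose an outer graph whose edges can all be traversed in one sweep of a tape.
\end{abstract}

\section{Introduction}

Our subject is the time needed to encode and decode a good code, so we first fix the model of computation.

A \emph{machine} is a deterministic Turing machine with a fixed finite alphabet and a fixed number of one-dimensional tapes. It is given the block length $n$ along with its input. \emph{Linear time} means $O(n)$ steps, including the time to build any graphs or tables. A family of codes is \emph{good} if its rate and relative distance are bounded away from zero.

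The fastest known good codes move bits along the edges of an expander. A machine pays for the distance its heads travel, and no linear-time method is known for moving bits along an arbitrary permutation. There is one easy case.

\begin{fact}\label{fact:sweep}
Let $f$ be a strictly increasing partial map on $n$ positions, given by the indicator strings of its domain and image. A machine can move each symbol $x_p$ to position $f(p)$ in linear time.
\end{fact}

Indeed, the reading head and the writing head only move to the right. We ask whether good codes can be encoded and decoded with operations of this kind.

\subsection{History: Linear-Time Codes and Random Access}

Sipser and Spielman~\cite{SS96}, building on Tanner~\cite{Tan81}, obtained good codes from expanders and decoded them in linear time on a random access machine (RAM). Three later constructions will be important to us.

\paragraph{Error reduction:} Spielman~\cite{Spi96} used expanders to remove most errors from a word whose check bits are themselves noisy. Applying this recursively, he obtained good codes with linear-time encoding and decoding on a RAM.

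\paragraph{Redistribution:} Guruswami and Indyk~\cite{GI05}, following Alon, Edmonds and Luby~\cite{AEL95}, spread the symbols of a high-rate code along an expander. Their codes approach the Singleton bound, again in linear time on a RAM.

\paragraph{Indexing:} Good efficient codes for insertions and deletions go back to Schulman and Zuckerman~\cite{SZ99}. Haeupler and Shahrasbi~\cite{HS17} attached a short label to each symbol, and used the labels to convert insertions and deletions into errors and erasures. This gives rate $1-\delta-\eps$ against $\delta n$ insertions and deletions. Near-linear decoding was studied in~\cite{HS18}, and Haeupler, Rubinstein and Shahrasbi~\cite{HRS19} reached time $n\polylog n$ at this rate. In the different regime of two edits, linear-time codes of low redundancy were found recently~\cite{LSYG26}.

\medskip

These algorithms meet three obstacles on tapes. First, routing bits along an expander by sorting costs a logarithmic factor or more. Second, an expander decoder needs about $\log n$ rounds, and it is fast only because it jumps directly to the few violated checks. Third, the known procedures for reading the labels take superlinear time even on a RAM. We know of no earlier good code with a linear-time machine, even for encoding alone.

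\subsection{Our result: Linear-Time Codes from Order-Preserving Expanders}

We overcome all three obstacles. For all constants $\delta,\eps>0$ with $\delta+\eps<1$, we give linear-time machines that encode and decode:
\begin{itemize}
\item binary codes of rate $1-\eps$ that correct $\Omega(n)$ errors (Theorem~\ref{thm:binary});
\item codes of rate $1-\delta-\eps$ over a constant alphabet that correct $a$ errors and $b$ erasures whenever $2a+b\le\delta n$ (Theorem~\ref{thm:singleton});
\item codes of rate $1-\delta-\eps$ over a constant alphabet that correct $\delta n$ insertions and deletions (Theorem~\ref{thm:insdel}).
\end{itemize}
We also get pairwise independent hashing in linear time (Corollary~\ref{cor:hash}). The hidden constants depend on $\delta$ and $\eps$, and they are very large.

Our point of departure is the work of Kopparty, Ron-Zewi and Saraf~\cite{KRS23}. They take the edge-vertex incidence graph of a spectral expander, and form its routed product with a constant-size unique neighbor expander. A small set of edges meets many vertices only lightly, and at those vertices the inner graph supplies unique neighbors. Any sufficiently small constant eigenvalue bound is enough for this argument. We spend this freedom on making the outer graph order-preserving, so that Fact~\ref{fact:sweep} applies.

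Expanders made of increasing maps are called \emph{monotone}. Dvir and Shpilka~\cite{DS11} obtained logarithmic degree from cyclic shifts. Dvir and Wigderson~\cite{DW10} got nearly constant degree from a variant of the zig-zag product~\cite{RVW02}, and discussed applications to Turing machine lower bounds. Bourgain and Yehudayoff~\cite{BY13} reached constant degree using $\mathrm{SL}_2(\mathbb R)$. Our decoder needs a further property: the maps must be translations on long intervals. In Section~\ref{sec:outer} we construct such graphs directly. We follow the recursive plan of~\cite{DW10}, but add a digit that absorbs the carry of each cyclic shift. Only a small fraction of the edges then violate the order. In the routed product these edges are coordinates of the code, and we simply leave them unused.

Translations can be applied to a run-length encoding without unpacking it. In Section~\ref{sec:codes} we use this to make the cost of the decoding rounds decrease geometrically. In Section~\ref{sec:insdel} we give labels that can be read in linear time, by passing shorter and shorter summaries up a hierarchy of windows.

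\section{Preliminaries}

This section describes the operations our machines perform, and then recalls the two kinds of expanders we use and their product. We write $[n]=\{0,\dots,n-1\}$ and identify $(a,v)\in[D]\times[m]$ with $am+v\in[Dm]$, and likewise for longer products. The Hamming weight of $x$ is $|x|$. Logarithms are binary. Every decoder is stopped by a linear-time clock, so we only analyze inputs that satisfy its promise.

\subsection{Slides}

\begin{definition}[Slide]
A \emph{slide with $P$ pieces} is a strictly increasing partial map $f:[n]\to[n']$ whose domain is a union of $P$ intervals, on each of which $f$ is a translation. It is specified by listing these intervals and their images. For $x\in\F_2^n$, the string $fx\in\F_2^{n'}$ has $x_p$ in position $f(p)$ and zeros elsewhere.
\end{definition}

The inverse $f^{-1}$ is also a slide. As a linear map it is the transpose of $f$.

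\begin{definition}[Slide program]
A \emph{slide program} is a straight-line program with a constant number of instructions, acting on binary strings of length $O(n)$. Each instruction does one of the following:
\begin{enumerate}
\item It applies a slide with $O(n^{17/18})$ pieces, which a machine can list in $O(n^{0.95})$ steps.
\item It applies a fixed Boolean function $\phi$ with $\phi(0,\dots,0)=0$ coordinatewise to strings of equal length.
\end{enumerate}
\end{definition}

In particular, a slide program can cut a string into a constant number of parts, and can concatenate such parts.

The \emph{$b$-code} of a string is obtained by cutting each maximal run into segments of length $b$ and at most one shorter segment. For each segment we write its bit and its length in binary. A string of length $n$ and weight $w$ has at most $2w+1+n/b$ segments.

\begin{lemma}\label{lem:slide}
Let $b\le n$ be a power of two. Given the $b$-codes of inputs of total weight $w$, a machine computes the $b$-codes of the outputs of a slide program in
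\[O\big((w+n/b)\log(2b)+n^{0.95}\big)\]
steps. The same bound holds for converting between $b$-codes and $2b$-codes. In particular, taking $b=1$, slide programs run in linear time on ordinary strings.
\end{lemma}

\begin{proof}
All intermediate strings have weight $O(w)$, and so have $O(w+n/b)$ segments. Keep each string on its own tape.

For a coordinatewise instruction, store the unread length of the current segment of each operand in a counter. Advance all operands by the smallest counter and output one segment. This costs $O(\log 2b)$ steps and finishes a segment of some operand.

A slide with $P$ pieces is a list of $O(P)$ commands of the forms ``skip $\ell$ bits'', ``copy $\ell$ bits'' and ``write $\ell$ zeros''. Cut them into $O(P+n/b)$ commands with $\ell\le b$. Counting down a binary counter has constant amortized cost, so this takes $P\polylog n+O((n/b)\log 2b)$ steps. Now proceed as before, finishing a segment or a command every $O(\log 2b)$ steps.

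One more pass, with a counter of $O(\log 2b)$ bits, merges or splits adjacent segments to produce the required code.
\end{proof}

\subsection{Spectral expanders}

A permutation $\Pi$ of $[D]\times[m]$ defines a $D$-regular bipartite multigraph with $m$ vertices on each side. If $\Pi(a,v)=(a',v')$, there is an edge from \emph{port} $a$ of the left vertex $v$ to port $a'$ of the right vertex $v'$. Let $M_\Pi(v,v')$ be the number of edges from $v$ to $v'$, divided by $D$. Let $J_m$ be the $m\times m$ matrix with all entries $1/m$.

\begin{definition}[Spectral expander]
We call $\Pi$ a \emph{$\lambda$-expander} if $\|M_\Pi-J_m\|\le\lambda$ in operator norm.
\end{definition}

Applying this to indicator vectors bounds the number of edges between a left set $A$ and a right set $B$:
\begin{equation}\label{eq:mix}
E(A,B)\le D|A||B|/m+\lambda D\sqrt{|A||B|}.
\end{equation}

\subsection{Unique neighbor expanders}

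A \emph{unique neighbor} of a left set $S$ is a right vertex with exactly one neighbor in $S$. We use the following standard consequence of the probabilistic method (see~\cite[Section 2.3]{KRS23}). For every $\beta'\in(0,1]$ there are $\tau'>0$ and $d\ge1$ such that, for all large $D$, some $d$-left-regular graph has $D$ left vertices, at most $\beta'D$ right vertices, and at least $d|S|/2$ unique neighbors for every left set $S$ with $|S|<\tau'D$.

Take $\beta'=\beta/1600$ and repeat every right vertex $200$ times. The adjacency matrix then gives the following.

\begin{lemma}[Inner graph]\label{lem:inner}
For every $\beta\in(0,1)$ there is $\tau\in(0,1)$ such that, for all large $D$, some $G\in\F_2^{r\times D}$ with $r\le\beta D/8$ satisfies $|Gu|\ge100|u|$ whenever $|u|\le2\tau D$.
\end{lemma}

For us $D$ is a constant, so $G$ is part of the machine's finite control.

\subsection{The routed product}

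The routed product~\cite{AC02,AD23} places a copy of the inner graph at every vertex of the outer graph. We use it on a subset of the edges, and write it as a matrix.

\begin{definition}[Routed product]
Let $f_1:[n]\to[D]\times[m]$ be injective and let $f_2=\Pi\circ f_1$. The \emph{routed product} of $\Pi$ and $G$ on the edges $f_1([n])$ is the linear map
\[Hx=(H^1x,H^2x),\qquad H^ix=(G\otimes I_m)f_ix .\]
\end{definition}

Thus $x$ is written on the chosen edges, the other edges hold zeros, and each vertex applies $G$ to the $D$ bits at its ports.

\section{Order-Preserving Expanders from Cyclic Shifts}\label{sec:outer}

In this section we construct the outer graph. It is a permutation that expands, and yet agrees with a slide on nearly all of its domain.

\begin{lemma}\label{lem:outer}
Let $t\ge4$ and $m$ be powers of two, and let $D=t^9$ and $N=Dm$. There are a permutation $\Pi$ of $[D]\times[m]$ and a set $Z\subseteq[N]$ such that:
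\begin{enumerate}
\item $|Z|\ge(1-4/t)N$, and $\Pi$ is increasing on $Z$.
\item $\Pi$ is an $(80\log t)/t$-expander.
\item $\Pi|_Z$ is a slide with at most $12N^{17/18}$ pieces, which a machine can list in $N^{17/18}\polylog N$ steps.
\end{enumerate}
\end{lemma}

The proof needs a small set of shifts that mixes a cyclic group. We use a version of the construction of Ajtai, Iwaniec, Koml\'os, Pintz and Szemer\'edi~\cite{AIKPS90}, and include its short proof.

\begin{lemma}\label{lem:shifts}
Let $t\ge4$, and let $h\le t^{18}$ be a power of two. Let $(T_a)_{a\in[t^4]}$ list the residues $sp^{-1}\bmod h$, where $1\le s\le t^3$ and $p$ ranges over the first $t$ odd primes. Let $A$ be the transition matrix of the walk $c\mapsto c+T_a\bmod h$ with uniform $a$. Then $\|A-J_h\|\le(19\log t)/t$.
\end{lemma}

\begin{proof}
Since $A$ is circulant, it suffices to bound $|\mathbb E_a\exp(2\pi ikT_a/h)|$ for $0<|k|\le h/2$. At most $\log h\le18\log t$ primes divide $k$. Let $p$ be one of our primes that does not, and note that $p\le t^2$. Choose $\rho\equiv kp^{-1}\pmod h$ with $|\rho|\le h/2$.

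If $|\rho|<h/(2p)$, then $|p\rho-k|<h$. This forces $p\rho=k$, a contradiction. Hence
\[\Big|\sum_{s=1}^{t^3}\exp(2\pi i\rho s/h)\Big|\le\frac h{2|\rho|}\le p\le t^2 .\]
Averaging over $p$ and $s$ gives at most $(18\log t+1)/t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
We use induction on $m$, for all $t$ at once. Put $h=\min(m,t^{18})$ and $m'=m/h$. If $m'=1$, let $\Pi'$ be the identity on $Z'=[h]\times[1]$. Otherwise $h=(t^2)^9$, and we let $\Pi',Z'$ be given by the lemma for $(t^2,m')$.

Write a point of $[N]$ as
\[(a,b,y,c,v)\in[t^4]\times[t^4]\times[t]\times[h]\times[m'].\]
Here $(a,b,y)$ is the port and $(c,v)$ is the vertex. Let $\sigma_1$ add $T_a\in[h]$ to the two-digit number $yh+c$, modulo $th$, leaving $a,b,v$ unchanged. Let $\sigma_2$ do the same with $T_b$. Define
\[\Pi=\sigma_2\circ(\mathrm{id}\times\Pi')\circ\sigma_1,\]
where $\Pi'$ acts on $(c,v)$.

\emph{Order.} Call a point good for $\sigma_i$ if $y\ne t-1$. On good points no wraparound occurs, so $\sigma_i$ is increasing there. Call a point good for $\mathrm{id}\times\Pi'$ if $(c,v)\in Z'$. This map is also increasing on its good points. Let $Z$ consist of the points for which each of the three maps is applied to a good point. Then $\Pi$ is increasing on $Z$. All three maps are permutations, so the complement of $Z$ has density at most $2/t+4/t^2\le4/t$.

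\emph{Expansion.} Whatever the value of $y$, the map $\sigma_1$ sends $c$ to $c+T_a\bmod h$, and similarly for $\sigma_2$. Since $a$ and $b$ are independent, $M_\Pi=(A\otimes I)Q(A\otimes I)$, where $Q$ is the permutation matrix of $\Pi'$. Also,
\[(J_h\otimes I)Q(J_h\otimes I)=J_h\otimes M_{\Pi'} .\]
By Lemma~\ref{lem:shifts} and the induction hypothesis,
\[\|M_\Pi-J_m\|\le2\|A-J_h\|+\|M_{\Pi'}-J_{m'}\|\le\frac{38\log t}t+\frac{160\log t}{t^2}\le\frac{80\log t}t .\]

\emph{Pieces.} Call $z$ a \emph{break} of a permutation $\pi$ if $z$ is the last point, or $\pi(z+1)\ne\pi(z)+1$, or exactly one of $z,z+1$ is good. Every break of a composition is the preimage of a break of one of its factors. Each $\sigma_i$ has at most three breaks for each pair $(a,b)$. So the density of breaks of $\Pi$ satisfies
\[\kappa(t,m)\le\frac6{tm}+\kappa(t^2,m'),\]
where the last term is absent if $m'=1$.

The product $tm$ at least halves in each recursive call. Thus $\kappa(t,m)\le12/(t_*m_*)$, where $(t_*,m_*)$ are the parameters of the last call. Moreover,
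\[N=t^9t^{18}\cdots t_*^9\,m_*\le(t_*m_*)^{18}.\]
So there are at most $12N^{17/18}$ breaks.

The same recursion lists a superset of the breaks of at most this size. Every map involved, its inverse, and membership in its good set can be evaluated in $\polylog N$ steps. Sorting the list gives the pieces.
\end{proof}

\section{Linear-Time Codes from Order-Preserving Expanders}\label{sec:codes}

We now form the routed product of the outer and inner graphs. Section~\ref{sec:one} shows that one round of local decoding removes most errors. Section~\ref{sec:all} shows that all the rounds together take linear time. Section~\ref{sec:inst} derives the codes.

Fix $\beta\in(0,1)$, take $\tau$ from Lemma~\ref{lem:inner}, and set $\alpha=\tau^2/100$. Fix a power of two $t\ge8$ so large that $G$ exists for $D=t^9$, and $\lambda=(80\log t)/t\le\tau/100$.

For $n\ge D$, let $N$ be the power of two with $2n\le N<4n$. Apply Lemma~\ref{lem:outer} with $m=N/D$. Then $|Z|\ge n$, and we let $f_1$ enumerate the first $n$ points of $Z$. Both $f_1$ and $f_2=\Pi\circ f_1$ are slides with $O(n^{17/18})$ pieces.

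Let $H_n$ be the resulting routed product. It has $2rm\le\beta n$ output bits, which we pad with zeros to length $\lfloor\beta n\rfloor$. To apply $G\otimes I_m$, cut the string into its $D$ parts of length $m$ and apply $G$ coordinatewise. Hence $H_n$ and its transpose are computed by slide programs.

\subsection{One round of decoding}\label{sec:one}

The next lemma allows noise $\nu$ in the check bits, as Spielman's recursion requires.

\begin{lemma}\label{lem:one}
There is a slide program $\Red$ such that, if $w=|e|+|\nu|\le\alpha n$, then
\[|e+\Red(H_ne+\nu)|\le w/4 .\]
\end{lemma}

We first look at a single vertex. For $s\in\F_2^r$, let $\Dec(s)$ be a word $\hat u$ of weight at most $\tau D$ that minimizes $|G\hat u+s|$. Note that $\Dec(0)=0$. Call $u\in\F_2^D$ \emph{light} if $|u|\le\tau D$, and \emph{heavy} otherwise.

\begin{lemma}\label{lem:local}
Let $\hat u=\Dec(Gu+\mu)$. If $u$ is light, then $|u+\hat u|\le|\mu|/50$. If $u$ is heavy, then $|u+\hat u|\le2|u|$.
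\end{lemma}

\begin{proof}
If $u$ is light, minimality gives $|G(u+\hat u)|\le2|\mu|$. Since $|u+\hat u|\le2\tau D$, Lemma~\ref{lem:inner} applies. If $u$ is heavy, then $|\hat u|\le|u|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
We decode on the left and then on the right, as in Z\'emor's algorithm~\cite{Zem01}. On input $(s_1,s_2)$, ignoring the padding, compute
\[c_1=f_1^{-1}\Dec(s_1),\qquad c_2=f_2^{-1}\Dec(s_2+H^2c_1),\]
and output $c_1+c_2$. Here $\Dec$ is applied at every vertex, so this is a slide program. The slides $f_i^{-1}$ discard corrections at unused ports. The error is zero at those ports, so the bounds of Lemma~\ref{lem:local} still hold.

Let $A$ be the set of left vertices at which $e$ is heavy, and put $e'=e+c_1$. By Lemma~\ref{lem:local}, $|e'|\le2w$, and at most $|\nu|/50$ edges of $e'$ have their left end outside $A$. Let $B$ be the set of right vertices at which $e'$ is heavy. Then $|A|\le w/(\tau D)$ and $|B|\le2w/(\tau D)$, so \eqref{eq:mix} gives
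\[E(A,B)\le\frac{2w^2}{\tau^2N}+\frac{2\lambda w}\tau\le\frac w{25}.\]
At most $E(A,B)+|\nu|/50$ edges of $e'$ end in $B$. Applying Lemma~\ref{lem:local} on the right,
\[|e'+c_2|\le2\Big(\frac w{25}+\frac{|\nu|}{50}\Big)+\frac{|\nu|}{50}\le\frac w4 .\qedhere\]
\end{proof}

\subsection{All rounds of decoding}\label{sec:all}

Repeating $\Red$ on ordinary strings would take $\Theta(n\log n)$ steps. We compress the strings more strongly in each round.

\begin{lemma}\label{lem:all}
A machine recovers $e$ from $H_ne$ in linear time whenever $|e|\le\alpha n$.
\end{lemma}

\begin{proof}
Put $e_0=e$, and define
\[s_j=H_ne_j,\qquad c_j=\Red(s_j),\qquad e_{j+1}=e_j+c_j .\]
Lemma~\ref{lem:one} gives $|e_j|\le n/4^j$. So $s_j$ and $c_j$ have weight $O(n/4^j)$, and $e_{T+1}=0$ for $T=\lceil\log_4n\rceil$.

In round $j$ the machine holds the $2^j$-code of $s_j$. It computes the $2^j$-code of $c_j$ and appends it to a storage tape. It then computes the $2^{j+1}$-code of $s_{j+1}=s_j+H_nc_j$.

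After round $T$ it takes the stored codes in reverse order. For $j=T,\dots,0$ it computes the $2^j$-code of $e_j=e_{j+1}+c_j$. By Lemma~\ref{lem:slide}, the total number of steps is
\[\sum_{j=0}^TO\big((j+1)n/2^j+n^{0.95}\big)=O(n).\qedhere\]
\end{proof}

\subsection{Instantiation}\label{sec:inst}

We first insert the two lemmas into the recursion of~\cite{Spi96}.

\begin{lemma}\label{lem:base}
There is $\gamma_0\in(0,1)$ and, for each power of two $k$, a linear code $C_k:\F_2^k\to\F_2^{4k}$ that machines encode, and decode from $\gamma_0k$ errors, in linear time. The transpose $C_k^{\mathsf T}$ is also computable in linear time.
\end{lemma}

\begin{proof}
Use $\beta=1/2$, and let $\gamma_0=\min(\alpha,1/D)$. For $k<D$ there are no errors to correct, and we repeat the message four times. For $k\ge D$ put
\[C_k(x)=(x,z,H_{2k}z),\qquad z=C_{k/2}(H_kx).\]

Suppose $(\tilde x,\tilde z,\tilde y)$ has at most $\gamma_0k$ errors. By Lemma~\ref{lem:one}, the word $\tilde z+\Red(H_{2k}\tilde z+\tilde y)$ is within distance $\gamma_0k/4$ of $z$. A recursive call therefore recovers $H_kx$. Lemma~\ref{lem:all}, applied to $H_k\tilde x+H_kx$, then recovers $x$. For the transpose, we have
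\[C_k^{\mathsf T}(x,z,y)=x+H_k^{\mathsf T}C_{k/2}^{\mathsf T}(z+H_{2k}^{\mathsf T}y).\]
Each of the three algorithms makes one recursive call, during which it keeps $O(k)$ symbols on a stack tape. So its running time satisfies $T(k)=T(k/2)+O(k)$.
\end{proof}

\begin{theorem}\label{thm:binary}
For every $\eps\in(0,1)$ there is $\gamma>0$ such that, for all large $n$, there is a binary linear code of length $n$ and rate at least $1-\eps$ that machines encode, and decode from $\gamma n$ errors, in linear time.
\end{theorem}

\begin{proof}
Let $k=\lceil(1-\eps)n\rceil$, and take $H_k$ with $\beta=\eps/16$. Pad $H_kx$ to length $k'$, the power of two with $\beta k\le k'<2\beta k$. Encode $x$ as $(x,C_{k'}(H_kx))$. This has length at most $k+\eps k/2\le n$, and we pad it to length $n$. Given at most $\min(\alpha,\gamma_0\beta)k$ errors, we recover $H_kx$ by Lemma~\ref{lem:base}, and then $x$ by Lemma~\ref{lem:all}.
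\end{proof}

Next we carry out the redistribution of~\cite{AEL95,GI05} along our outer graph. A word with $a$ errors and $b$ erasures is said to have $2a+b$ \emph{half-errors}.

\begin{theorem}\label{thm:singleton}
Let $\delta,\eps>0$ with $\delta+\eps<1$. There are arbitrarily large constant alphabets $\Sigma=\F_2^s$ for which the following holds. For every large power of two $n$, there is a code in $\Sigma^n$ of rate at least $1-\delta-\eps$ that machines encode, and decode from $\delta n$ half-errors, in linear time.
\end{theorem}

\begin{proof}
Let $\gamma$ be given by Theorem~\ref{thm:binary} for $\eps/2$. Apply Lemma~\ref{lem:outer} afresh, with $m=n$ and any constant $t$ so large that
\[4/t\le\eps\gamma/8\qquad\text{and}\qquad\lambda=(80\log t)/t\le\eps\sqrt\gamma/12.\]
Take a Reed--Solomon code over $\F_D$ of length $D=t^9$ and dimension $k_0=D-\lfloor(\delta+\eps/2)D\rfloor$. It corrects $(\delta+\eps/2)D$ half-errors.

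Encode the message by the binary code of length $nk_0\log D$, and cut the result into $n$ equal parts. Left vertex $u$ encodes the $u$-th part by the Reed--Solomon code and writes the symbols on its ports. The symbols on edges of $Z$ are moved to the right. Each right vertex outputs the contents of its ports, with zeros for missing edges, as one symbol of $\Sigma=\F_D^D$. The rate is at least $(1-\eps/2)k_0/D\ge1-\delta-\eps$.

The decoder moves the symbols back, treats edges outside $Z$ as erased, and decodes at each left vertex. Let $g(v)\in\{0,1,2\}$ count the half-errors at right vertex $v$. The mean of $g$ is at most $\delta$, and $\|(M_\Pi-J_n)g\|^2\le4\lambda^2n$. Hence $(M_\Pi g)(u)>\delta+\eps/4$ for at most $64\lambda^2n/\eps^2\le\gamma n/2$ left vertices $u$. At most $\gamma n/2$ left vertices have more than $\eps D/4$ edges outside $Z$. All other left vertices decode correctly, so the binary decoder recovers the message.

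The local operations have constant size. Moving the symbols amounts to applying $\Pi|_Z$ or its inverse to a constant number of binary strings, one of which marks the unerased symbols. So both directions take linear time.
\end{proof}

Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS08} obtained linear-size circuits for pairwise independent hashing from linear-size encoders. Their construction now runs on tapes.

\begin{corollary}\label{cor:hash}
For every large power of two $n$, there is a pairwise independent family of maps $\F_2^n\to\F_2^n$, with keys of $O(n)$ bits, that a machine evaluates in linear time.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:singleton}, with $\delta=1-\gamma_0/4$, $\eps=\gamma_0/8$ and $s$ large, gives an encoder $K:\F_2^n\to(\F_2^s)^{4n}$ whose codewords pairwise agree in fewer than $\gamma_0n$ positions. The key consists of uniform $a_p\in\F_2^s$ for $p\in[4n]$ and a uniform $b\in\F_2^n$. Map $x$ to
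\[b+C_n^{\mathsf T}\big(\langle a_p,K(x)_p\rangle\big)_{p\in[4n]} .\]
For $x\ne x'$, the difference of the two vectors of inner products is uniform on the set $S$ where $K(x)$ and $K(x')$ differ, and is zero elsewhere. The distance of $C_n$ exceeds $\gamma_0n$, so no nonzero codeword vanishes on $S$. Thus $C_n^{\mathsf T}$ maps $\F_2^S$ onto $\F_2^n$, and the difference of the two hash values is uniform. Adding $b$ makes the pair uniform.
\end{proof}

\section{Codes for Insertions and Deletions from Nested Labels}\label{sec:insdel}

In this section we carry out the indexing reduction of~\cite{HS17} in linear time, using a different string of labels.

\begin{lemma}\label{lem:index}
For every $\eps>0$ there are a finite alphabet $\Gamma$ and, for all large $n$, a string $\sigma\in\Gamma^n$ computable in linear time, with the following property. Let $\Sigma$ be any constant alphabet and let $c\in\Sigma^n$. Suppose that $k\le n$ insertions and deletions are applied to $((c_p,\sigma_p))_{p\in[n]}$. From the result, a machine computes in linear time a word with at most $k+\eps n$ half-errors relative to $c$.
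\end{lemma}

The decoder finds the position of each symbol one digit at a time. Section~\ref{sec:level} defines the labels and analyzes one level. Section~\ref{sec:levels} runs all levels in linear time. Section~\ref{sec:inst2} derives the codes.

\subsection{One level}\label{sec:level}

Fix $j_0\ge2$ with $36/2^{j_0}\le\eps$. For $j\ge0$ put
\[r_j=2^{j+j_0},\qquad q_j=r_j^2,\qquad L_{j+1}=q_jL_j,\qquad W_{j+1}=r_jL_j,\]
where $L_{-1}=L_0=W_0=1$. Let $J$ be least with $L_J\ge n$.

\paragraph{Blocks and labels.} The \emph{$j$-blocks} are the consecutive intervals of length $L_j$ in $[L_J]$. Each $j$-block has a \emph{header} in $\F_{q_j}^2$, defined from the top down. The single $J$-block has header $(0,0)$.

Since $q_{j+1}^2\le q_j^3$, padding and regrouping bits gives an injection $h\mapsto P_h$ from $\F_{q_{j+1}}^2$ to the polynomials of degree at most $2$ over $\F_{q_j}$. Identify $\F_{q_j}$ with $[q_j]$. Inside a $(j+1)$-block with header $h$, the $i$-th $j$-block has header $(i,P_h(i))$. The label $\sigma_p$ is the header of the $0$-block $\{p\}$, so $\Gamma=\F_{q_0}^2$.

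\paragraph{Windows and claims.} The received word has length at most $2n$. For $j<J$, cut it into consecutive \emph{$j$-windows} of length $W_j$, the last possibly shorter. The whole word is the single $J$-window. For $j<J$ we have $W_j\le L_j<n$, so there are at most $3n/W_j$ windows at level $j$. Each $(j+1)$-window is a union of $O(q_j^2)$ of them, which we call its \emph{children}.

At level $j$ some received symbols are still \emph{alive}. Each live symbol \emph{claims} a header in $\F_{q_j}^2$ and an offset in $[L_j]$. We maintain the following invariant: within a $j$-window, the live symbols claim the same header and strictly increasing offsets.

A live symbol is \emph{right} if it was not inserted, and it claims the header of its original $j$-block and its original offset in that block. Otherwise it is \emph{wrong}. The \emph{score} $S_j$ is the number of right symbols minus the number of wrong ones. At level $0$ every symbol is alive and claims its own label and offset $0$. So $S_0=n-k$.

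\paragraph{Passing to the next level.} We delete conflicting symbols in pairs, an idea familiar from the Boyer--Moore majority algorithm~\cite{BM91}. Deleting a pair that contains a wrong symbol cannot lower the score.

A symbol claiming header $(i,v)$ and offset $o$ has \emph{new offset} $o'=iL_j+o$ and \emph{cell} $\lfloor o'/L_{j-1}\rfloor$. In each $(j+1)$-window we do the following.
\begin{enumerate}
\item Start with an empty stack, and process the children from left to right. While the top of the stack and the first live symbol of the current child both exist, and the cell of the former is at least the cell of the latter, delete both. Then push the remaining live symbols of the child, in order.
\item Say that a symbol claiming $(i,v)$ \emph{agrees} with $h$ if $v=P_h(i)$. Choose a header $h$ with which the most remaining symbols agree. If $j+1=J$, choose $h=(0,0)$ instead. Suppose that $a$ symbols agree and $b$ do not. Delete the $b$ that disagree, and also the last $\min(a,b)$ that agree. The others now claim $h$ and their new offsets.
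\end{enumerate}
After Step 1 the new offsets are strictly increasing, so the invariant is preserved.

\begin{lemma}\label{lem:score}
For every $j<J$ we have $S_{j+1}\ge S_j-18n/r_j$.
\end{lemma}

\begin{proof}
Call a $(j+1)$-window \emph{pure} if all its non-inserted symbols come from one $(j+1)$-block. The $J$-window is pure. Non-inserted symbols keep their order, so distinct impure windows span distinct block boundaries. There are therefore at most $n/L_{j+1}$ impure windows. Each loses at most $2W_{j+1}$ in score, for a total of $2n/r_j$.

From now on consider pure windows. In these, the new offset of a right symbol is its true offset in its $(j+1)$-block.

Step 1 lowers the score only when it deletes two right symbols. The earlier of the two has the smaller true offset, so their cells must be equal. This cannot happen for $j=0$. For $j\ge1$, the two symbols come from the same $(j-1)$-block and lie in different $j$-windows. There are at most $2n/W_j$ boundaries between $j$-windows, and at most one $(j-1)$-block has symbols on both sides of each. So Step 1 loses at most $2nL_{j-1}/W_j=4n/r_j$ in total.

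For Step 2, let $h^*$ be the true header of the window, chosen arbitrarily if all its symbols were inserted and $j+1<J$. Every right symbol agrees with $h^*$. If $h=h^*$, then the $b$ disagreeing symbols are wrong, and at most $b$ others are deleted. The remaining right symbols stay right, so nothing is lost. This covers the case $j+1=J$.

Suppose that $h\ne h^*$, and let $R$ be the number of right symbols before Step 2. The window's score is then $2R-a-b$, and $R\le a$ by the choice of $h$.
\begin{itemize}
\item If $a<b$, the score is negative before the step and zero after it.
\item If $a\ge b$, the score after the step is at least $b-a$. The polynomials $P_h$ and $P_{h^*}$ agree at no more than two points, and the new offsets are distinct. So at most $2L_j$ symbols agree with both headers, and $R\le b+2L_j$. The score before the step was therefore at most $b-a+4L_j$.
\end{itemize}
Hence Step 2 loses at most $4L_j\cdot3n/W_{j+1}=12n/r_j$ in total. Adding the three losses proves the lemma.
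\end{proof}

\subsection{All levels}\label{sec:levels}

The number of levels is unbounded, so the machine cannot visit every symbol at every level. It works with summaries instead.

\begin{proof}[Proof of Lemma~\ref{lem:index}]
At level $J$ the live symbols claim distinct positions. Place their $\Sigma$-parts at these positions, ignore claims outside $[n]$, and erase all other positions. By Lemma~\ref{lem:score}, the number of half-errors is at most
\[n-S_J\le k+\sum_{j\ge0}18n/r_j\le k+\eps n .\]

We turn to the running time. Since $q_j=2^{O(j+1)}$ and $W_j=2^{\Omega(j^2)}$, every constant $C$ satisfies
\begin{equation}\label{eq:sum}
\sum_{j<J}q_j^C\cdot n/W_j=O(n).
\end{equation}
So we may spend $q_j^{O(1)}$ steps on each $j$-window, and on each $j$-block that meets $[n]$. This covers constructing the field by exhaustive search, and arithmetic on numbers of $O(\log L_{j+1})$ bits. In particular, writing out the headers level by level computes $\sigma$ in linear time. The decoder has three phases.

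\emph{Upward phase.} The \emph{summary} of a $j$-window consists of its claimed header and the number of its live symbols with each value of $\lfloor o/L_{j-1}\rfloor$. It has length $q_j^{O(1)}$. The summaries of the children of a $(j+1)$-window are adjacent on the tape, and they determine both steps. Step 1 deletes pairs in batches, each of which exhausts one of the counts. Step 2 tries all $q_{j+1}^2$ headers. So the parent's summary is computed in $q_j^{O(1)}$ steps.

The live symbols of a child all claim the same header, so they agree or disagree together. Hence the two steps remove only a prefix and a suffix of the child's live symbols, or all of them. Those that remain form an interval of ranks. For each child we record this interval, and the first coordinate $i$ of its header, on a storage tape.

\emph{Downward phase.} The symbols of a window that are still alive at level $J$ also form an interval of ranks. Given this interval for a parent, the stored records determine it for each child. We compute these intervals level by level, from the top. At level $0$ they tell us which received symbols are alive at the end.

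During the same passes we build a list containing a token $(j,i)$ for every $j$-window with $j<J$. The list runs from left to right, with each window placed before its descendants. A token of level $j$ is copied $O(j+1)$ times, which \eqref{eq:sum} allows. The final claim of a live symbol is $\sum_{j<J}i_jL_j$, where $(j,i_j)$ is the most recent token of level $j$ when that symbol is reached.

\emph{Output phase.} Scan the list together with the received word. Keep two binary registers on parallel tracks, with the low bits at the head: the claimed position $X$, and the number $Y$ of symbols written. A third track records, for each bit, whether $X$ and $Y$ agree on that bit and all higher ones. Then testing $X=Y$ takes constant time, and changing the lowest $\ell$ bits of a register takes $O(\ell)$ steps.

A token $(j,i)$ overwrites one digit of $X$, in $O(\log L_{j+1})$ steps. At a live symbol, write erasures and increment $Y$ until $Y=X$. Then write the symbol and increment $Y$ again. This is correct because the final claims are strictly increasing. Stop after $n$ output symbols, padding with erasures if the list ends first. The increments cost $O(n)$ in total, and the tokens cost $O(n)$ by \eqref{eq:sum}.
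\end{proof}

\subsection{Instantiation}\label{sec:inst2}

It remains to attach the labels to the codes of Theorem~\ref{thm:singleton}.

\begin{theorem}\label{thm:insdel}
Let $\delta,\eps>0$ with $\delta+\eps<1$. There is a constant alphabet over which, for every large power of two $n$, there is a code of length $n$ and rate at least $1-\delta-\eps$ that machines encode, and decode from $\delta n$ insertions and deletions, in linear time.
\end{theorem}

\begin{proof}
Take $\Gamma$ and $\sigma$ from Lemma~\ref{lem:index} for $\eps/3$. Apply Theorem~\ref{thm:singleton} with parameters $\delta+\eps/3$ and $\eps/3$, choosing $\Sigma$ so that $\log|\Gamma|\le(\eps/3)\log|\Sigma|$. Attach $\sigma_p$ to the $p$-th symbol of each codeword. The rate is at least
\[(1-\delta-2\eps/3)(1-\eps/3)\ge1-\delta-\eps .\]
Lemma~\ref{lem:index} turns $\delta n$ insertions and deletions into at most $(\delta+\eps/3)n$ half-errors, and Theorem~\ref{thm:singleton} corrects them.
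\end{proof}

\end{document}
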